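\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[hidelinks]{hyperref}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Hg}{\mathrm{Hg}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cB}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
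\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Real multiplication, spinor sheaves, and products of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For infinitely many totally real fields $E$ of degree four and six, we construct K3 surfaces with real multiplication by $E$ and prove the Hodge conjecture for all their powers. Every totally real quartic field containing $\sqrt2$ or $\sqrt5$ occurs. We also exhibit K3 surfaces of Picard number two which admit algebraic Hodge similarities of every multiplier, and whose product with any K3 surface satisfies the Hodge conjecture. All these surfaces are shown to be dominated by products of curves. The curves are obtained from a Kuga--Satake construction for perverse sheaves on the multiplicative group.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{K3 surfaces and the Hodge conjecture}
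Let $X$ be a complex projective K3 surface with rational transcendental lattice $T(X)$. The field $E_X\coloneqq\End_{\mathrm{Hdg}}(T(X))$ is CM or totally real, and the Hodge conjecture for $X^2$ asks that its elements be algebraic. Hodge isometries are algebraic by Buskin \cite{Bus} and Huybrechts \cite{Huy}. Together with \cite{RM}, this settles the conjecture for all powers of $X$ when $E_X$ is CM. Two kinds of Hodge morphisms escape this argument: real multiplication, and Hodge similarities between surfaces which are not Hodge isometric.

\smallskip
Varesco \cite{Var} proved that $\sqrt2$ and $\sqrt3$ are algebraic on families of K3 surfaces of Picard number ten and fourteen, respectively. He also showed that Hodge similarities are algebraic whenever the Kuga--Satake correspondences are. The Kuga--Satake correspondence is known to be algebraic, and the Hodge conjecture holds for all powers, for countably many families of Picard number sixteen \cite{Par,Sch,Var2,Flo,FF}. The preprint \cite{OAI1} treats a family of Picard number fourteen. In these cases $T(X)$ has dimension at most eight, so a totally real $E_X$ has degree at most two. In higher degree, van Geemen and Sch\"utt \cite{vGS} realized some real cyclotomic fields by explicit cycles coming from dihedral covers. As far as we know, the Hodge conjecture for $X^2$ has been verified in examples for only finitely many totally real fields $E_X$ of degree greater than two. Proofs for all K3 surfaces were posted in October 2026 \cite{OAI2}, but were withdrawn because of a sign error, see \cite{LS}. We use neither \cite{OAI1} nor \cite{OAI2}.

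\subsection{Real multiplication and Hodge similarities}
Our first result reaches infinitely many fields of higher degree, including fields which are not Galois over $\Q$.

\begin{thm}[Theorem \ref{thm:fields}]\label{intro:fields}
Let $E$ be one of the following fields:
\begin{enumerate}
\item a totally real quartic field containing $\sqrt2$ or $\sqrt5$;
\item a sextic field $F(\sqrt d)$, where $F=\Q(\cos\frac{2\pi}7)$ and $d\in F$ is a norm from $\Q(e^{2\pi i/7})$.
\end{enumerate}
Then, there are infinitely many K3 surfaces $X$ with $E_X\simeq E$ such that the Hodge conjecture holds for all powers of $X$.
\end{thm}

The second result concerns Hodge similarities. Here, the multiplier is arbitrary and the transcendental lattice has dimension twenty.

\begin{thm}[Theorem \ref{thm:sim}]\label{intro:sim}
There is a two-dimensional family of K3 surfaces whose very general member $X$ has Picard number two, has $E_X=\Q(\cos\frac{2\pi}{11})$, and satisfies the following:
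\begin{enumerate}
\item for every $\lambda\in\Q_{>0}$, there are a K3 surface $X'$ and a Hodge similarity $T(X)\to T(X')$ of multiplier $\lambda$;
\item the Hodge conjecture holds for $X\times X'$ for every K3 surface $X'$.
\end{enumerate}
\end{thm}

The surfaces in both theorems belong to four explicit families of the kind introduced in \cite{vGS}. These have dimensions $4,4,3,2$ and very general Picard numbers $6,6,4,2$. We prove the Hodge conjecture for all powers of all their members (Corollary \ref{cor:families}). The full conjecture remains open: for a given field $E$, Theorem \ref{intro:fields} provides a countable set of surfaces, and not all surfaces with real multiplication by $E$.

\subsection{Spinor sheaves and products of curves}
The geometric input is the following statement, which holds for a whole tower of elliptic surfaces of unbounded geometric genus.

\begin{thm}[Theorem \ref{thm:dpc} and \ref{thm:powers}]\label{intro:dpc}
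Let $A,B\in\C[u]$ have degree at most two and three, respectively. Assume that $\Delta\coloneqq4A^3+27B^2$ does not vanish at $\pm2$ and that $A^3/\Delta$ is not constant. Then, for every $n\ge1$, the surface
\[
y^2=x^3+A(t^n+t^{-n})\,x+B(t^n+t^{-n})
\]
is dominated by a product of two curves. The Hodge conjecture holds for all powers of every K3 surface dominated by it.
\end{thm}

The transcendental cohomology of this tower is made of twisted cohomology groups of one perverse sheaf $N$ on $\Gm$. The symmetry $t\mapsto1/t$ makes $N$ a quadratic object for the convolution product. In Section \ref{sec:spin}, we construct a spinor module $\cS$ for its Clifford algebra. The Kuga--Satake construction suggests that the twisted cohomology groups of $\cS$ should look like the first cohomology of curves. In Section \ref{sec:finite}, we prove by reduction modulo $p$ that $\cS$ has finite monodromy. Thus, $\cS$ does define a curve, and in Section \ref{sec:alg} we show that the Clifford multiplication is algebraic. Theorems \ref{intro:fields} and \ref{intro:sim} are deduced in Section \ref{sec:app}.

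\smallskip
Several ideas come from earlier work. The convolution formalism is due to Loeser and Sabbah \cite{LoS}, Gabber and Loeser \cite{GL}, and Katz \cite{Ka12}. Detecting finite monodromy by the $p$-adic integrality of traces is a method of Katz \cite[Sec.\ 8.14]{Ka90}, and our descent argument follows the one for rigid local systems, see \cite{EG}. The use of a pencil $f(x)g(y)=t$ to dominate all surfaces in a tower is due to Berger \cite{Ber}. The role of determinants for the powers of a K3 surface was identified in \cite{Var2}, and \cite{OAI1} deduces the Hodge conjecture for all powers from the algebraicity of the full Kuga--Satake correspondence. We do not prove the latter for our surfaces. Finally, the proof of Theorem \ref{intro:fields} combines transfers of quadratic forms, as in \cite{vG,BGS}, with a variant of Green's density argument for Noether--Lefschetz loci.

\section{Main definitions}\label{sec:def}
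K3 surfaces are projective, and varieties are complex except in Section \ref{sec:finite}. Curves are allowed to be disconnected. A class with complex coefficients is called \textit{algebraic} if it is a $\C$-linear combination of cycle classes.

\smallskip
Let $X$ be a K3 surface. If $E_X$ is totally real, then $m\coloneqq\dim_{E_X}T(X)$ is at least three \cite{vG}. Moreover, $T(X)_\C=\bigoplus_\sigma T_\sigma$, where $\sigma$ runs over the embeddings of $E_X$, and the complexified Hodge group is $\prod_\sigma\mathrm{SO}(T_\sigma)$ by \cite{Zar}. Following \cite{Var}, a \textit{Hodge similarity of multiplier $\lambda$} is a Hodge isomorphism which multiplies the intersection form by $\lambda\in\Q$.

\smallskip
The category of homological motives generated by curves is semisimple and Tannakian \cite{Lie,Jan}. Let $G$ be the subgroup of its Tannakian group which acts trivially on $\Q(1)$, and let $\Hg\subseteq G$ be the Hodge group. They act on the cohomology of any product of curves and of surfaces dominated by products of curves. On such a variety, a class is algebraic if and only if it is fixed by $G$. By the Lefschetz $(1,1)$ theorem, for all curves $C,C'$ we have
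\begin{equation}\label{eq:lefschetz}
\Hom_{\Hg}(H^1(C,\C),H^1(C',\C))=\Hom_G(H^1(C,\C),H^1(C',\C)).
\end{equation}

\subsection{Convolution}
We recall some facts from \cite{GL} and \cite[Ch.\ 2, 3]{Ka12}. They hold for complex coefficients as well as for $\ell$-adic ones. A perverse sheaf on $\Gm$ is \textit{negligible} if its Euler characteristic is zero. It is then a shifted local system on $\Gm$. The quotient $\cP$ of the category of perverse sheaves by the negligible ones is Tannakian for the multiplicative convolution $*$. The unit is the skyscraper sheaf $\delta_1$, and the dimension is the Euler characteristic. The dual $M^\vee$ is the pullback of the Verdier dual of $M$ by $\iota\colon t\mapsto1/t$.

We represent objects of $\cP$ by perverse sheaves with no non-zero negligible subobject or quotient. Morphisms in $\cP$ are then ordinary morphisms. The convolutions $M*_!M'$ and $M*_*M'$ are perverse, the natural map between them has negligible kernel and cokernel, and $M*M'$ is its image.

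For $\theta\in\Q/\Z$, let $L_\theta$ be the local system on $\Gm$ with monodromy $e^{2\pi i\theta}$. We call $\theta$ \textit{good} for $M$ if neither of $e^{\pm2\pi i\theta}$ is an eigenvalue of the monodromy of $M$ at $0$ or $\infty$. In this case,
\[
\omega_\theta\coloneqq H^0_c(\Gm,\bullet\otimes L_\theta)=H^0(\Gm,\bullet\otimes L_\theta)
\]
is a fibre functor on the Tannakian category generated by $M$.

\smallskip
Let $s\coloneqq-t\partial_t$, so that $tf(s)=f(s+1)t$. A \textit{difference module} is a finite-dimensional $\C(s)$-vector space with a bijection $t$ which is semilinear for the shift $s\mapsto s+1$. The \textit{Mellin transform} sends a perverse sheaf with associated regular holonomic $\mathscr D$-module $\mathcal M$ to $\C(s)\otimes_{\C[s]}\mathcal M$. It is a fully faithful exact tensor functor from $\cP$ to difference modules, see \cite[Sec.\ 1]{LoS}. Difference modules of rank one are classified by $\C(s)^*$ modulo the functions $g(s+1)/g(s)$, that is, by $\C^*\times\Z[\C/\Z]$. In particular, $\cP$ has only finitely many invertible objects of any given finite order.

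\subsection{The elliptic surfaces}
\begin{defn}
A pair $(A,B)$ is \textit{admissible} if it satisfies the hypotheses of Theorem \ref{intro:dpc}. We then denote by $Y_n\to\p^1$ the smooth relatively minimal model of the elliptic surface defined there, and we set
\[
a\coloneqq\max\{\tfrac14\deg A,\tfrac16\deg B\}\in\{\tfrac16,\tfrac14,\tfrac13,\tfrac12\}.
\]
\end{defn}
We fix an admissible pair until the end of Section \ref{sec:alg}. The fibres of $Y_1$ at $0$ and $\infty$ are of type $\mathrm{II}^*$, $\mathrm{III}^*$, $\mathrm{IV}^*$, or $\mathrm I_r^*$, according to the four values of $a$. In each case, their monodromy has eigenvalues $e^{\pm2\pi ia}$.

\begin{lem}\label{lem:forms}
The forms $t^{j-1}dt\wedge dx/y$ with $j\in\Z$ and $|j|<na$ are a basis of $H^0(Y_n,\Omega^2)$. The same holds over a field of characteristic prime to $6n$.
\begin{proof}
On $\Gm$, the function $t^n+t^{-n}$ ramifies only over $\pm2$. The bounds on the degrees then show that the equation is minimal there. At $t=0$, a minimal invariant differential is $t^{-\lceil na\rceil}dx/y$. Hence, our form is regular over $0$ if and only if $j>-na$. The condition at $\infty$ is symmetric.
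\end{proof}
\end{lem}

Let $V$ be the local system of the first cohomology groups of the smooth fibres of $Y_1$, with complex coefficients. As $Y_1$ is not isotrivial, its monodromy is Zariski dense in $\mathrm{SL}_2$. We write $j$ for any open inclusion of curves. Then, $N\coloneqq j_*V[1]$ is a simple object of $\cP$, and every $\theta\ne\pm a$ is good for it. The orthogonal complement in $H^2(Y_n,\C)$ of the zero section and of the components of the fibres is
\[
\textstyle\bigoplus_{n\theta=0}T_\theta,\quad\text{where }T_\theta\coloneqq H^1(\p^1,j_*(V\otimes L_\theta)).
\]
This is the eigenspace decomposition for the action of $\mu_n$. For $\theta\neq\pm a$, we have $T_\theta=\omega_\theta(N)$. The subspace $T_a+T_{-a}$, if it occurs, is defined over $\Q$ and has type $(1,1)$ by Lemma \ref{lem:forms}. So it consists of algebraic classes.

The singular points of $N$ come in pairs $z\neq1/z$, so $N$ has even dimension $2k$. The identification $\iota^*V=V$ and the symplectic form on $V$ give a perfect pairing $N*N\to\delta_1$. On $T_\theta$, it is $(x,y)\mapsto x\cup\iota^*y$. Hence, it is symmetric, and we may form the Clifford algebra $\Cl(N)$ in $\cP$. As an object, $\Cl(N)$ is isomorphic to $\bigwedge^*N$.

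\section{The spinor sheaf}\label{sec:spin}
In a Tannakian category, the Clifford algebra of a quadratic object need not be an endomorphism algebra. For $N$, the Mellin transform reduces this question to Tsen's theorem.

\begin{prop}\label{prop:spin}
There is a semisimple object $\cS$ of $\cP$ of dimension $2^k$ with the following properties:
\begin{enumerate}
\item there is a morphism $\kappa\colon N\to\cS*\cS^\vee$ which extends to an isomorphism of algebras $\Cl(N)\simeq\cS*\cS^\vee$;
\item $\cS\simeq\cS^\vee*\nu$, where either $\nu=\delta_1$, or $a\ne1/2$ and $\nu$ is the middle extension of the rank-one local system defined by $((1-t)^2/t)^{\pm a}$;
\item every $\theta\ne\pm a$ is good for $\cS$.
\end{enumerate}
\end{prop}

Let $R$ be the localization of $\C[s]$ in which $s-b$ is inverted for all $b\in\pm a+\Z$. Let $\cO\subseteq\C(s)$ be the local ring at $s=\infty$. We call an $\cO$-lattice $L$ in a difference module \textit{regular} if $tL=L$ and the $\C$-linear action of $t$ on $L/s^{-1}L$ is semisimple. Denote by $\mathcal M$ the $\mathscr D$-module of $N$, and by $M$ its Mellin transform.

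\begin{lem}\label{lem:lattices}
The $R$-module $M_R\coloneqq R\otimes_{\C[s]}\mathcal M$ is free of rank $2k$, and the symmetric form of $M$ is unimodular on it. Moreover, $M$ has a regular lattice $L$ such that the eigenvalues of $t$ on $L/s^{-1}L$ are singular points of $N$.
\begin{proof}
The module $\mathcal M$ is simple, and it has no torsion over $\C[t]$ or over $\C[s]$. A generator $e$ is killed by a Fuchsian operator $\sum_{i=0}^rt^ip_i(s)$. The roots of $p_0$ and $p_r$ give the exponents at $0$ and $\infty$, so they lie in $\pm a+\Z$. It follows that $e,te,\dots,t^{r-1}e$ generate $M_R$, which is therefore free. The values of the form on $M_R$, and its discriminant, generate fractional ideals of $R$ which are invariant under the shift. Both are then equal to $R$.

\smallskip
Let $Q(t)\coloneqq\prod(t-z)$ be the product over the singular points of $N$, and let $d$ be its degree. By regularity, $\mathcal M$ is generated by the restriction of a logarithmic lattice $\mathcal E$ on $\p^1$. After twisting at $\infty$, we may assume that $\mathcal E$ is globally generated. Then, $W\coloneqq H^0(\mathcal E)$ satisfies
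\[
\textstyle Q(t)sW\subseteq H^0(\mathcal E(d\infty))=\sum_{i=0}^dt^iW.
\]
Let $L\subseteq M$ be the $\cO$-span of the right-hand side. Commuting $s$ with $Q(t)$, we get $Q(t)W\subseteq s^{-1}L$. By Nakayama's lemma, $L$ is spanned by the $t^iW$ with $i<d$, and also by those with $i>0$. Hence, $tL=L$, the module $L$ spans $M$, and $Q(t)$ kills $L/s^{-1}L$.
\end{proof}
\end{lem}

\begin{lem}\label{lem:realize}
Let $\Sigma$ be a free $R$-module of finite rank with a semilinear bijection $t$. Assume that $\Sigma\otimes_R\C(s)$ has a regular lattice $L$. Then, it is the Mellin transform of an object of $\cP$ for which every $\theta\ne\pm a$ is good.
\begin{proof}
Let $v$ be a basis of $\Sigma\cap L$ over the principal ideal domain $R\cap\cO$, written as a column. Then, $tv=\Theta(s)v$, where $\Theta$ is invertible over $R\cap\cO$ and $\Theta_\infty\coloneqq\Theta(\infty)$ is semisimple. By partial fractions, there are constant matrices $\Gamma_i$ with
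\[
\Theta(s)=\Theta_\infty+\Gamma_1(s-\Gamma_0)^{-1}\Gamma_2,
\]
such that the eigenvalues of $\Gamma_0$ lie in $\pm a+\Z$. Setting $w\coloneqq(s-\Gamma_0)^{-1}\Gamma_2v$, we get
\[
(t-\Theta_\infty)v=\Gamma_1w,\qquad sw=\Gamma_0w+\Gamma_2v.
\]
Consider the $\mathscr D$-submodule generated by the entries of $v$ and $w$. It spans the given difference module. Away from the eigenvalues of $\Theta_\infty$, it is a quotient of the Fuchsian system
\[
-t\partial_tw=\bigl(\Gamma_0+\Gamma_2(t-\Theta_\infty)^{-1}\Gamma_1\bigr)w.
\]
It is therefore regular holonomic. Up to sign, the residues of this system at $\infty$ and $0$ are $\Gamma_0$ and $\Gamma_0-\Gamma_2\Theta_\infty^{-1}\Gamma_1$. The latter has characteristic polynomial $\det(s-\Gamma_0)\det\Theta(s)/\det\Theta_\infty$. So both have eigenvalues in $\pm a+\Z$.
\end{proof}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:spin}]
By Lemma \ref{lem:lattices}, $\Cl(M_R)$ is an Azumaya algebra over $R$. As $\mathrm{Br}(R)\subseteq\mathrm{Br}(\C(s))=0$, it is isomorphic to $\End_R(\Sigma)$ for a free module $\Sigma$ of rank $2^k$. The map $t$ extends to a semilinear automorphism of $\Cl(M_R)$. Since $R$ is principal, the Skolem--Noether theorem gives a semilinear bijection $t$ of $\Sigma$ which is compatible with the Clifford multiplication. We are free to multiply it by a unit of $R$.

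\smallskip
Let us arrange that $\Sigma$ has a regular lattice. We may work over $\C((1/s))$. Since $(s+1)^{-i}\equiv s^{-i}$ modulo $s^{-i-1}$, successive approximation lifts the eigenspace decomposition of $L/s^{-1}L$ to a $t$-stable decomposition $\bigoplus_zL_z$ of the completion of $L$. Comparing leading terms, we see that $L_z$ and $L_{z'}$ are orthogonal unless $zz'=1$. No $z$ is equal to $\pm1$. Choosing one point in each pair $\{z,1/z\}$, we get a $t$-stable lattice $L'$ in a maximal isotropic subspace. So $\bigwedge^*L'$ is a lattice in a spinor module, which we identify with $\Sigma\otimes\C((1/s))$. The two actions of $t$ on this module differ by a scalar. After multiplying $t$ on $\Sigma$ by a power of $s-a$, this scalar is a unit at $\infty$. Then, $\bigwedge^*L'$ defines a regular lattice.

\smallskip
There is a perfect bilinear form $\beta$ on $\Sigma$ for which the elements of $M_R$ are self-adjoint, and it is unique up to $R^*$. Hence, $\beta(tv,tw)(s)=f(s)\beta(v,w)(s+1)$ for some $f\in R^*$. As $t$ preserves a lattice at $\infty$, we have $f\in\cO^*$. By rescaling $\beta$, we reduce to
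\[
f=c\,\bigl((s-a)/(s+a)\bigr)^e,\qquad c\in\C^*,\ e\in\Z,
\]
with $e=0$ if $a=1/2$. Multiplying $t$ by $g\in R^*\cap\cO^*$ preserves the regular lattice and multiplies $f$ by $g^2$. So we may assume that $c=1$ and $e\in\{0,1\}$. The rank-one difference module defined by $f$ is trivial for $e=0$. For $e=1$, it comes from the $\mathscr D$-module generated by $t^{-a}(1-t)^{2a-1}$.

\smallskip
Lemma \ref{lem:realize} now gives an object $\cS$ which satisfies (3). Properties (1) and (2) follow from the full faithfulness of the Mellin transform. Finally, $\cS*\cS^\vee\simeq\bigwedge^*N$ is semisimple. The Tannakian group of $\cS$ is thus reductive modulo scalars, hence reductive.
\end{proof}

\section{Finiteness of the monodromy}\label{sec:finite}
The aim of this section is the following:

\begin{thm}\label{thm:finite}
The sheaf $\cS$ is the middle extension of a local system with finite monodromy.
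\end{thm}

Let $\cS_0=j_*\cL[1]$ be a simple summand of $\cS$ which is not a skyscraper sheaf, with $\cL$ a local system on $U\subseteq\Gm$. By \cite{Cas}, we can choose a prime $\ell$ and an isomorphism $\C\simeq\overline\Q_\ell$ for which the monodromy matrices of all such summands are integral. We then view $\cS$ as an $\ell$-adic sheaf. Let $K\subseteq\C$ be a finitely generated field containing $\mu_{12}$, the coefficients of $A$ and $B$, the singular points of $N$ and $\cS$, and a point $x_0\in U$. The sheaves $N$ and $\nu$ are defined over $K$, and the pairing on $N(1)$ is Galois invariant.

\begin{lem}\label{lem:descent}
After a finite extension of $K$, the sheaf $\cL$ is defined over $K$, and there is a character $\varepsilon$ of $\Gal(\overline K/K)$ with the following property. For every $n$ and every $\theta\ne\pm a$ of order $n$, there is a $\Gal(\overline K/K(\mu_n))$-equivariant injection
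\begin{equation}\label{eq:square}
\textstyle\omega_\theta(\cS_0)^{\otimes2}\hookrightarrow\varepsilon\otimes\omega_\theta(\nu)\otimes\bigwedge^*(T_\theta(1)).
\end{equation}
\begin{proof}
A Galois conjugate of $\cS$ is again a spinor module for $\Cl(N)$. So it has the form $\cS*I$, with $I$ invertible. As $(\det\cS)^{*2}\simeq\nu^{*2^k}$ is Galois invariant, the order of $I$ divides $2^{k+1}$. Hence, $\cS$ and $\cL$ have finitely many conjugates. The stabilizer of the class of $\cL$ is closed, since it is defined by equalities of traces. So we may assume that it is all of $\Gal(\overline K/K)$.

The point $x_0$ splits $\pi_1(U_K)\to\Gal(\overline K/K)$. By Schur's lemma, the intertwining operators define a continuous homomorphism $\Gal(\overline K/K)\to\mathrm{PGL}(\cL_{x_0})$. On an open subgroup, it lifts to a homomorphism to a torsion-free compact subgroup of $\mathrm{SL}(\cL_{x_0})$. This defines $\cL$ over a finite extension of $K$.

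\smallskip
Fix $\theta_0\ne\pm a$, and enlarge $K$ so that $L_{\theta_0}$ is defined over it. Let
\[
\Gamma\subseteq\mathrm{GL}(\omega_{\theta_0}(\cS_0))\times\mathrm O(T_{\theta_0}(1))\times\mathrm{GL}(\omega_{\theta_0}(\nu))
\]
be the Tannakian group of $\cS_0\oplus N(1)\oplus\nu$ over $\overline K$. It is reductive, and it acts irreducibly on each of the three spaces. The Galois group preserves the spaces of morphisms over $\overline K$ between tensor constructions on these sheaves, so it normalizes $\Gamma$. A reductive group and its centralizer generate a subgroup of finite index of its normalizer. After a further finite extension, the Galois group therefore acts through $\Gamma\cdot Z$, where $Z$ is the group of scalars $(z_0,1,z_1)$.

It follows that Galois acts on all the spaces $\Hom_{\overline K}(\cS_0*\cS_0,\nu*N(1)^{*i})$ by the same character, given by $z_1z_0^{-2}$. By Proposition \ref{prop:spin}, $\cS_0*\cS_0$ embeds into $\nu*\bigwedge^*N$ over $\overline K$. Applying $\omega_\theta$ to this embedding gives the result.
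\end{proof}
\end{lem}

We now reduce modulo a prime. Choose a model of $K$, smooth over $\Z$, on which the singular points and $x_0$ give disjoint sections of $\Gm$. We also ask that $\Delta(\pm2)$ and the leading coefficients of $A$, $B$, and $\Delta$ be invertible. Take a closed point with residue field $\F_q$ of characteristic $p\equiv1\bmod12$, where $p$ does not divide the order of the profinite geometric monodromy group of $\cL$. This is possible as that group is virtually pro-$\ell$.

The inertia group acts trivially on the prime-to-$p$ fundamental group of $U_{\overline K}$. So it acts on $\cL_{x_0}$ by scalars, and these are trivial by our choice of the lift. Hence, $\cL$ specializes to a tame sheaf over $\F_q$ with the same geometric monodromy. For $\theta$ of order prime to $p$, the cohomology groups in \eqref{eq:square} commute with specialization, by tameness.

For a character $\chi$ of $\F_{q^r}^*$ with $\chi^{12}\neq1$, we write $\omega_\chi$ and $T_\chi$ for the corresponding twisted cohomology groups. They carry an action of the Frobenius of $\F_{q^r}$. By a \textit{valuation} we mean a real valuation $v$ of $\overline\Q_\ell$ with $v(q)=1$.

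\begin{lem}\label{lem:slopes}
For every valuation $v$, there is $b\in\R$ such that the following holds. For all $r$ and all characters $\chi$ of $\F_{q^r}^*$ with $\chi^{12}\ne1$, the Frobenius eigenvalues on $\omega_\chi(\cS_0)$ have valuation in $[rb,r(b+1)]$.
\begin{proof}
Write $q^r=p^f$, and let $n$ be the order of $\chi$. Using $v$, write $\chi$ as the power of exponent $-\theta(p^f-1)$ of the Teichm\"uller character, with $\theta\in\frac1n\Z/\Z$. Denoting by $\|\cdot\|$ the distance to $\Z$, set
\[
h\coloneqq\tfrac1f\,\#\{0\le i<f:\|p^i\theta\|<a\}\in[0,1].
\]
We first show that the eigenvalues on $\bigwedge^*(T_\chi(1))$ have valuation in $[-rh,rh]$.

\smallskip
The space $T_\chi$ is part of a $\mu_n$-eigenspace of $H^2(Y_n)$. By \cite{KM}, we may compute the slopes of this eigenspace in crystalline cohomology. The absolute Frobenius permutes the eigenspaces in the orbit $\mathfrak o$ of $\theta$ under multiplication by $p$, so they all have the same slopes. Let $H$ be the part of $H^2(Y_n,W\cO_{Y_n})$ belonging to $\mathfrak o$, modulo torsion. By \cite[II.2, II.3]{Ill}, $H$ is a lattice in the part of slope less than one. The cokernel of the Verschiebung on $H$ has dimension $\sum(1-\lambda)$, where $\lambda$ runs over the slopes of $H$. This cokernel is a quotient of the $\mathfrak o$-part of $H^2(Y_n,\cO_{Y_n})$, which has dimension $h\cdot\#\mathfrak o$ by Lemma \ref{lem:forms}. Hence, the negative valuations of the eigenvalues on $T_\chi(1)$ add up to at least $-rh$. Since Frobenius is orthogonal on $T_\chi(1)$, the positive ones add up to at most $rh$. This proves the claim.

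\smallskip
Let $J$ be the eigenvalue on $\omega_\chi(\nu)$. If $\nu=\delta_1$, then $J=1$. Otherwise, $J$ is a Jacobi sum, and Stickelberger's theorem gives
\[
v(J)=\frac rf\sum_{i=0}^{f-1}\bigl(\{p^i\theta+\alpha\}+\{-2\alpha\}-\{p^i\theta-\alpha\}\bigr),
\]
where $\{\cdot\}$ is the fractional part. Here, $\alpha\in\{a,-a\}$ depends only on $v$, because $p\equiv1\bmod12$. For $\alpha=-a$, the summand is $1$ if $\|p^i\theta\|<a$, and it is $0$ otherwise. For $\alpha=a$, the two values are exchanged. Thus, one of the formulas $v(J)=0$, $v(J)=rh$, $v(J)=r(1-h)$ holds for all $r$ and $\chi$.

By \eqref{eq:square}, every eigenvalue $\gamma$ on $\omega_\chi(\cS_0)$ satisfies
\[
2v(\gamma)-rv(\varepsilon(\mathrm{Frob}_q))\in v(J)+[-rh,rh].
\]
The right-hand side lies in $[0,2r]$ in the second case, and in $[-r,r]$ in the other two.
\end{proof}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
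After a twist by a constant, which only changes $b$, we may assume that $\det\cL$ has finite order over $\F_q$. Fix a valuation $v$, and let $b$ be as in Lemma \ref{lem:slopes}. We show that all Frobenius eigenvalues on the stalks of $\cL$ have valuation zero.

\smallskip
Let $f_r$ be the trace function of $j_*\cL$ on $\F_{q^r}^*$. By the trace formula, $\sum_xf_r(x)\chi(x)$ has valuation at least $rb$ whenever $\chi^{12}\ne1$. Since $v(q^r-1)=0$, Fourier inversion gives
\[
v(f_r(x)-f_r(x'))\ge rb\qquad\text{if }x/x'\in(\F_{q^r}^*)^{12}.
\]
Let $x\in U(\F_{q^r})$ have Frobenius eigenvalues $\gamma_j$, and let $\alpha_j$ be the eigenvalues at $x_0\in U(\F_q)$. As $q\equiv1\bmod12$, the quotient $x/x_0$ is a twelfth power in $\F_{q^{12r}}$. Therefore,
\[
\textstyle v\bigl(\sum_j\gamma_j^{12i}-\sum_j\alpha_j^{12ri}\bigr)\ge12rib\qquad\text{for all }i\ge1.
\]
The generating series of these differences is then a rational function with no pole of valuation greater than $-12rb$. So the multisets $\{\gamma_j^{12}\}$ and $\{\alpha_j^{12r}\}$ have the same elements of valuation less than $12rb$. By Poincar\'e duality, Lemma \ref{lem:slopes} holds for the dual of $\cL$ with $-b$ in place of $b$. Hence, the two multisets also have the same elements of valuation greater than $12rb$.

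\smallskip
Let $\alpha$ be one of the $\alpha_j$ with $v(\alpha)\ne b$. We claim that it is a root of unity. By the above and by Chebotarev's theorem, the identity $\det(g^{12}-z^{12})=0$ holds for all $(g,z)$ in the algebraic monodromy group of $\cL\oplus\alpha^{\deg}$. The geometric algebraic monodromy group of $\cL$ has finite index in the arithmetic one \cite[Sec.\ 1.3]{WeilII}. If $\alpha$ had infinite order, the former group would thus contain $(1,z)$ for every $z$, which violates the identity. This proves the claim. We conclude that each $v(\gamma_j)$ is either $0$ or $rb$. As their sum is zero, they all vanish.

\smallskip
By \cite[Thm.\ VII.6]{Laf}, the Frobenius eigenvalues of $\cL$ are algebraic numbers of bounded degree. They have absolute value one at the infinite places and are units at the finite places prime to $p$. We have just shown that they are units above $p$. So they are roots of unity of bounded order. By Chebotarev's theorem, a fixed power of every element of the algebraic monodromy group is unipotent. As this group is reductive, it is finite.

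\smallskip
It remains to exclude skyscraper summands. If $\delta_z$ were a summand of $\cS$, the Clifford multiplication $N*\delta_z\to\cS$ would be non-zero. A translate of $N$ would then be a summand of $\cS$, although its monodromy is infinite.
\end{proof}

\section{Products of curves and algebraic classes}\label{sec:alg}
By Theorem \ref{thm:finite}, there are a smooth projective curve $C$ and a finite map $f\colon C\to\p^1$ such that $\cS$ and $\cS^\vee$ are direct summands of $f_*\C[1]$ on $\Gm$. Let $C^\circ\coloneqq f^{-1}(\Gm)$, and consider
\[
\mu\colon C^\circ\times C^\circ\to\Gm,\quad(x,y)\mapsto f(x)f(y).
\]
Denote by $C_n$ the normalization of the pullback of $C$ by $t\mapsto t^n$.

\begin{thm}\label{thm:dpc}
For every $n$, the surface $Y_n$ is dominated by a component of $C_n\times C_n$.
\begin{proof}
The sheaf $\cS*_*\cS^\vee$ is a direct summand of $R\mu_*\C[2]$. Over a small open set $U\subseteq\Gm$, the morphism $\kappa$ therefore induces an injection of local systems
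\[
\kappa_U\colon V\hookrightarrow R^1\mu_*\C.
\]
Let $V'\subseteq R^1\mu_*\C$ be the first cohomology of the smooth compactifications of the fibres. The quotient has finite monodromy, so $\kappa_U$ lands in $V'$.

By the theorem of the fixed part \cite[Sec.\ 4]{HodgeII}, $\Hom(V,V')$ carries a rational Hodge structure of weight zero. Since $V$ is irreducible, $V\otimes\Hom(V,V')\to V'$ is an injective morphism of variations of Hodge structures. This forces $\Hom(V,V')$ to be of type $(0,0)$. So it is spanned by homomorphisms from the relative Jacobian of $\mu$ to $Y_1|_U$. Choose a relative divisor $Z$ of the same degree $e>0$ on all components of the fibres, and compose with $x\mapsto ex-Z$. We obtain
\begin{equation}\label{eq:maps}
\textstyle\kappa_U=\sum_ic_i\varphi_i^*,
\end{equation}
where $c_i\in\C$ and $\varphi_i\colon\mu^{-1}(U)\to Y_1$ are morphisms over $U$. As $\kappa_U\ne0$, some $\varphi_i$ is dominant. The function $\mu$ is an $n$-th power on $C_n\times C_n$, so each $\varphi_i$ lifts to a rational map $C_n\times C_n\dashrightarrow Y_n$.
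\end{proof}
\end{thm}

In particular, the group $G$ acts on $H^2(Y_n)$. Let $\theta\ne\pm a$ satisfy $n\theta=0$. The spaces $P_\theta\coloneqq\omega_\theta(\cS)$ and $\omega_\theta(\cS^\vee)$ are direct summands of $H^1(C_n,\C)$, cut out by combinations of components of $C_n\times_{\p^1}C_n$. The duality between them is given by a combination of components of the curve $\mu=1$. So they are dual representations of $G$.

\begin{prop}\label{prop:clifford}
The map $\kappa_\theta\coloneqq\omega_\theta(\kappa)\colon T_\theta\to\End(P_\theta)\subseteq H^2(C_n\times C_n,\C)$ is algebraic. It induces a $G$-equivariant isomorphism
\[
\textstyle\bigwedge^*T_\theta\simeq\Cl(T_\theta)\xrightarrow{\simeq}\End(P_\theta).
\]
\begin{proof}
Let $W\subseteq C_n\times C_n$ be the preimage of $\mu^{-1}(U)$, and let $H\subseteq H^2(C_n\times C_n,\C)$ be spanned by the curves in its complement. This is the kernel of the restriction to $W$. As $H$ contains an ample class, the intersection form is non-degenerate on it. The orthogonal projection $\mathrm{pr}$ onto $H^\perp$ is then algebraic.

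\smallskip
Let $x\in T_\theta$. Since $U$ and the fibres of $\mu$ are affine curves, we have
\[
H^2(\mu^{-1}(U),\mu^*L_\theta)=H^1(U,R^1\mu_*\C\otimes L_\theta).
\]
By \eqref{eq:maps}, the classes $\kappa_\theta(x)$ and $\sum_ic_i\varphi_i^*x$ thus have the same restriction to $W$.

Next, we check that $\kappa_\theta(x)\in H^\perp$. This class lies in $H^1\otimes H^1$, so it is orthogonal to the curves contracted by a projection. The other curves outside $W$ are components of fibres of $\mu$ over points $z\in\Gm$. The restriction to the compactly supported cohomology of such a fibre factors through the natural map
\[
H^0_c(\Gm,(\cS*_!\cS^\vee)\otimes L_\theta)\to\mathcal H^0(\cS*_!\cS^\vee)_z.
\]
Neither side changes when $\cS*_!\cS^\vee$ is replaced by its quotient $\cS*\cS^\vee$. As $\kappa_\theta(x)$ comes from $N$ and $\mathcal H^0(N)=0$, its image vanishes.

We conclude that $\kappa_\theta=\mathrm{pr}\circ\sum_ic_i\varphi_i^*$ is algebraic, hence $G$-equivariant. The last statement follows by applying the fibre functor $\omega_\theta$ to Proposition \ref{prop:spin}.
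\end{proof}
\end{prop}

\begin{thm}\label{thm:powers}
Let $X$ be a K3 surface dominated by $Y_n$ for some $n$. Then, the Hodge conjecture holds for all powers of $X$.
\begin{proof}
If $E_X$ is CM, this follows from \cite{Bus,RM}, see also \cite{Var2}. Assume that $E_X$ is totally real. It suffices to show that $G$ acts on $T(X)_\C$ through the Hodge group $\prod_\sigma\mathrm{SO}(T_\sigma)$.

The pullback embeds $T(X)_\C$ into $\bigoplus_{\theta\ne\pm a}T_\theta$, and its components $\pi_\theta$ are $G$-equivariant. Fix $\sigma$, and choose $\theta$ such that $\pi_\theta$ is non-zero, hence injective, on $T_\sigma$. The line $\bigwedge^m\pi_\theta(T_\sigma)\subseteq\bigwedge^*T_\theta$ is fixed pointwise by $\Hg$. By Proposition \ref{prop:clifford} and \eqref{eq:lefschetz}, it is fixed pointwise by $G$. So $G$ preserves the subspace $\pi_\theta(T_\sigma)$ and acts on it with determinant one.

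A $G$-stable complement of $\ker\pi_\theta$ is stable under $\Hg$. It is then a sum of some of the $T_\tau$, and it contains $T_\sigma$. Hence, $G$ preserves $T_\sigma$ and acts on it with determinant one. It also preserves the intersection form, which is algebraic.
\end{proof}
\end{thm}

\section{Applications}\label{sec:app}
Let $D_n(v,c)$ be the Dickson polynomial, defined by $D_n(t+c/t,c)=t^n+(c/t)^n$. Van Geemen and Sch\"utt \cite{vGS} observed that deforming $v^n$ to $D_n(v,c)$ turns complex multiplication by $\zeta\coloneqq e^{2\pi i/n}$ into real multiplication by $F\coloneqq\Q(\zeta+\zeta^{-1})$. We use the following four instances of their construction:
\[
\begin{array}{c|c|c|c|c}
n&k&(\deg A,\deg B)&F&22-2k[F:\Q]\\\hline
5&4&(1,2)&\Q(\sqrt5)&6\\
8&4&(1,2)&\Q(\sqrt2)&6\\
7&3&(1,1)&\Q(\cos\frac{2\pi}7)&4\\
11&2&(0,1)&\Q(\cos\frac{2\pi}{11})&2
\end{array}
\]
In each case, $\Delta$ has degree $k$. Let $\cB$ be the variety of triples $b=(A,B,c)$, with $A$ and $B$ of the given degrees, such that $\Delta(D_n(v,c))$ has no multiple root. For $n$ odd, let $X_b$ be the minimal model of
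\begin{equation}\label{eq:family}
y^2=x^3+A(D_n(v,c))\,x+B(D_n(v,c)).
\end{equation}
For $n=8$, the polynomial $D_8$ depends only on $w=v^2$, and we let $X_b$ be the minimal model of $y^2=x^3+w^2A(D_8)x+w^3B(D_8)$. This is birational to the quotient of \eqref{eq:family} by $(v,y)\mapsto(-v,-y)$. The four Weierstrass equations are minimal, with coefficients of degrees $(5,10)$, $(6,11)$, $(7,7)$, and $(0,11)$. So the $X_b$ form a family of K3 surfaces with constant types of singular fibres.

\begin{cor}\label{cor:families}
The Hodge conjecture holds for all powers of $X_b$, for every $b\in\cB$. If $c\ne0$, the surface $X_b$ is dominated by a product of curves, so its Chow motive is of abelian type.
\begin{proof}
If $c\neq0$, substitute $v=\sqrt c\,(t+1/t)$. As $\pm2c^{n/2}$ are critical values of $D_n$, they are not roots of $\Delta$. So the pair $(A(c^{n/2}u),B(c^{n/2}u))$ is admissible, and Theorems \ref{thm:dpc} and \ref{thm:powers} apply. If $c=0$, the automorphism $v\mapsto\zeta v$ shows that $E_{X_b}$ is CM.
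\end{proof}
\end{cor}

To go further, we need to describe the periods of these families. The next statement follows the ideas of \cite{vGS}.

\begin{prop}\label{prop:periods}
There is a variation of Hodge structures $\Lambda_b\subseteq H^2(X_b,\Q)$ over $\cB$, containing $T(X_b)$, with a self-adjoint action of $F$ such that $\dim_F\Lambda_b=2k$. Moreover:
\begin{enumerate}
\item the $F$-bilinear form $\Phi$ whose trace is the intersection form is itself the trace of a hermitian form of rank $k$ over $\Q(\zeta)$;
\item the image of the period map has dimension $k$;
\item for very general $b$, we have $T(X_b)=\Lambda_b$ and $E_{X_b}=F$.
\end{enumerate}
\begin{proof}
Set $\eta\coloneqq\zeta+\zeta^{-1}$. The conic $v^2-\eta vv'+v'^2=c(4-\eta^2)$ is a symmetric correspondence which preserves $D_n(v,c)$. It gives each general fibre of $D_n$ the structure of an $n$-gon. It lifts to the surfaces \eqref{eq:family}, and it acts on the orthogonal complement of the zero section and of the components of the fibres. Let $\Lambda_b$ be the subspace on which the minimal polynomial of $\eta$ kills this action. For $n$ odd, the remaining part comes from the rational surface $y^2=x^3+A(u)x+B(u)$. For $n=8$, the space $\Lambda_b$ is the part which descends to $X_b$. In all cases, $\Lambda_b$ contains $T(X_b)$.

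For $c\ne0$, the eigenspaces of $F$ on $\Lambda_{b,\C}$ are algebraically isomorphic to the spaces $T_\theta$, where $\pm\theta$ has order $n$. They have dimension $2k$, since $Y_1$ has $2k$ nodal fibres over $\Gm$. For $c=0$, the correspondence is $g+g^{-1}$, where $g$ is the automorphism $v\mapsto\zeta v$. This proves (1).

\smallskip
The differential of $(A,B)\mapsto\Delta$ is injective when $A$ and $B$ are coprime. So the roots $u_1,\dots,u_k$ of $\Delta$ may be chosen generically. The nodal fibres lie over the roots of $\prod_i(D_n(v,c)-u_i)$. Hence, the elliptic fibration determines $(c,u_1,\dots,u_k)$ up to order and rescaling of $v$. A K3 surface has countably many elliptic fibrations. By the Torelli theorem, the period image has dimension at least $k$, and at least $k-1$ on the locus $c=0$. As $\dim\cB=k+2$ and two rescalings preserve $X_b$, we get (2).

\smallskip
For $c=0$, the periods lie in the $(k-1)$-dimensional ball defined by an eigenspace of $g$, so they fill an open subset of it. At a very general point of this ball, there is no non-zero Hodge class and the endomorphism field is $\Q(\zeta)$. By specialization, a very general $b\in\cB$ has $T(X_b)=\Lambda_b$ and $F\subseteq E_{X_b}\subseteq\Q(\zeta)$. The equality $E_{X_b}=\Q(\zeta)$ would confine all periods to the ball, contradicting (2).
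\end{proof}
\end{prop}

Let $(\Lambda,\Phi)$ be the underlying quadratic space over $F$. It has signature $(2,2k-2)$ at one real place $\sigma_1$, and it is negative definite at the others. We denote by $\Omega$ the period domain of $\Lambda\otimes_{\sigma_1}\R$, which has dimension $2k-2$. For $k\ge3$, our families are not open in $\Omega$. However, they have complementary dimension to the loci with real multiplication by a quadratic extension of $F$.

\begin{lem}\label{lem:transfer}
Let $E=F(\sqrt d)$ be a totally real quadratic extension. Assume that $k=4$, or that $k=3$ and $d$ is a norm from $\Q(\zeta)$. Then, $\Phi\simeq\mathrm{Tr}_{E/F}\Psi$ for a form $\Psi$ of rank $k$ over $E$, which has signature $(2,k-2)$ at one real place and is negative definite at the others. If $k=4$, we can arrange that $\det\Psi$ is not a square.
\begin{proof}
Let $\mathcal N\subseteq F^*$ be the group of norms from $E$. The form $\mathrm{Tr}_{E/F}\langle y\rangle$ has determinant $d\,\mathrm{Nm}(y)$, and binary forms with the same determinant are similar. As $-d\in\mathcal N$, a binary form $P$ is such a trace if and only if $-\det P\in\mathcal N$.

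Let $\langle\alpha\rangle\oplus\Phi'$ be a form of rank at least four over $F$. By the Hasse--Minkowski theorem, $\Phi'\oplus\alpha\langle1,-d\rangle$ is isotropic. So $\Phi'$ represents some $\beta\in-\alpha\mathcal N$, and the plane $\langle\alpha,\beta\rangle$ is a trace. By weak approximation, $\beta$ can be given any sign at $\sigma_1$ that $\Phi'$ takes there. Repeating this, we write $\Phi=P_1\oplus\dots\oplus P_k$, where $P_1,\dots,P_{k-1}$ are traces and $P_1$ is indefinite at $\sigma_1$.

Write $\Q(\zeta)=F(\sqrt{-\delta})$. By Proposition \ref{prop:periods}, $\det\Phi=\delta^k$ up to squares. Hence, $-\det P_k\in(-\delta)^k\mathcal N$. For $k=3$, the hypothesis on $d$ is equivalent to $-\delta\in\mathcal N$. So $P_k$ is a trace in both cases, and we get $\Psi=\langle y_1,\dots,y_k\rangle$. Exactly two of the planes are indefinite at $\sigma_1$. Replacing one $y_i$ by its conjugate if necessary, we place both positive directions at the same place of $E$.

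\smallskip
Finally, take a plane $P_i$ which is definite at all places. We may multiply $y_i$ by any $e\in F^*$ represented by $\langle1,\det P_i\rangle$, without changing $P_i$ or the signatures. Such elements $e$ fall into infinitely many square classes of $F$, and only two square classes become trivial in $E$. This proves the last statement.
\end{proof}
\end{lem}

\begin{thm}\label{thm:fields}
Let $E$ be as in Theorem \ref{intro:fields}. Then, in one of the families with $n=5,7,8$, the points $b$ with $E_{X_b}\simeq E$ are dense. In particular, there are infinitely many K3 surfaces with endomorphism field $E$ all of whose powers satisfy the Hodge conjecture.
\begin{proof}
Choose the family for which $E/F$ satisfies the hypotheses of Lemma \ref{lem:transfer}. The period map to the Shimura variety of $\mathrm{SO}(\Phi)$ is algebraic \cite{Bor}. By Proposition \ref{prop:periods}, its image is Hodge generic and has dimension $k<2k-2$. So the closure of the image is not a special subvariety. By the Andr\'e--Oort conjecture for Shimura varieties of abelian type \cite{Tsi}, the points $b$ for which $\Lambda_b$ has commutative Hodge group lie in a proper closed subvariety of $\cB$. Let $b_0$ be a point outside it at which the period map has rank $k$. A neighbourhood of $b_0$ maps onto a submanifold $Z\subseteq\Omega$ through the period $z$ of $b_0$.

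\smallskip
Write $\Lambda\otimes_{\sigma_1}\R=\Pi\oplus H$, where $\Pi$ is the positive plane of $z$ and $H=\Pi^\perp$. The tangent space of $\Omega$ at $z$ is $H_\C$. Choose a real subspace $H'\subseteq H$ of dimension $k-2$ such that $H'_\C$ is a complement of the tangent space of $Z$. Then, the period domain of $\Pi\oplus H'$ meets $Z$ transversally at $z$.

By Lemma \ref{lem:transfer}, $E$ acts on $\Lambda$ with an eigenspace of signature $(2,k-2)$. By Witt's theorem, an element of $\mathrm{SO}(\Lambda\otimes_{\sigma_1}\R)$ maps this eigenspace to $\Pi\oplus H'$. Approximate it by $g\in\mathrm{SO}(\Phi)(F)$, and conjugate the action of $E$ by $g$. By transversality, the period domain of the new eigenspace still meets $Z$ near $z$. Hence, there are points $b$ arbitrarily close to $b_0$ at which $E$ acts by Hodge endomorphisms.

\smallskip
For such $b$, we have $E\subseteq E_{X_b}$ and $\dim_ET(X_b)\le k\le4$. Suppose that $E_{X_b}$ is CM. As the Hodge group is not commutative, $T(X_b)$ has dimension at least two over $E_{X_b}$. Then, $k=4$, $T(X_b)=\Lambda_b$, and $\Psi$ is the trace of a hermitian form of rank two. This is impossible, since $\det\Psi$ is not a square. So $E_{X_b}$ is totally real. As $T(X_b)$ has dimension at least three over it, $E_{X_b}=E$. We conclude by Corollary \ref{cor:families}.
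\end{proof}
\end{thm}

We finally turn to Hodge similarities. Here, we need to compare the spinor modules of two different surfaces.

\begin{lem}\label{lem:two}
There is a dense Zariski open subset $\cB^\circ\subseteq\cB$ with the following property. If $b,b'\in\cB^\circ$ and $\End_{\mathrm{Hdg}}(\Lambda_b)=F$, then every Hodge isomorphism $\psi\colon\Lambda_b\to\Lambda_{b'}$ is algebraic.
\begin{proof}
Apply Proposition \ref{prop:clifford} at a point of $\cB$ which is generic over $\overline\Q$. The curve $C_n$, the cycles defining the projectors onto the $P_\theta$, and the cycles defining the $\kappa_\theta$ spread out over a smooth connected variety which dominates $\cB$. Let $\cB^\circ$ be a dense open subset of its image. For $b,b'\in\cB^\circ$, we get spinor modules $P_\theta,P'_\theta$ for $T_\theta,T'_\theta$ as in Proposition \ref{prop:clifford}. They lie in one connected family. So, for each $\tau\in\mathrm{Aut}(\C)$ acting on the coefficients, $\tau P_\theta$ and $\tau P'_\theta$ have the same Hodge numbers.

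\smallskip
The map $\psi$ is $F$-linear, because $F$ acts on both lines $H^{2,0}$ by $\sigma_1$. It thus has components $\psi_\theta\colon T_\theta\to T'_\theta$, and it suffices to show that they are $G$-equivariant. Since $T_\theta$ is irreducible under $\Hg$, we may rescale $\psi_\theta$ to an isometry. There is then an isomorphism $\varphi\colon P_\theta\to P'_\theta$, unique up to a scalar, with
\begin{equation}\label{eq:conj}
\kappa'_\theta(\psi_\theta x)=\varphi\circ\kappa_\theta(x)\circ\varphi^{-1}\qquad\text{for all }x\in T_\theta.
\end{equation}
By uniqueness, $\Hg$ acts on $\varphi$ by a character $\xi$, and $P'_\theta\simeq P_\theta\otimes\xi$. The equality of Hodge numbers shows that all conjugates of $\xi$ are trivial on the Hodge circle. The conjugates of this circle generate $\Hg$, so $\xi=1$. By \eqref{eq:lefschetz}, $\varphi$ is $G$-equivariant. By \eqref{eq:conj}, so is $\psi_\theta$.
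\end{proof}
\end{lem}

\begin{thm}\label{thm:sim}
Let $X$ be a very general member of the family with $n=11$. For every $\lambda\in\Q_{>0}$, there is a K3 surface $X'$ with a Hodge similarity $T(X)\to T(X')$ of multiplier $\lambda$. For every K3 surface $X'$, all Hodge morphisms $T(X)\to T(X')$ are algebraic, and the Hodge conjecture holds for $X\times X'$.
\begin{proof}
Let $e\in F$ be totally positive. Hermitian forms over $\Q(\zeta)$ are classified by their rank, their signatures, and their determinant modulo norms. As $k=2$, multiplication by $e$ changes none of these. By Proposition \ref{prop:periods}, there is then $g_e\in\mathrm{GL}_F(\Lambda)$ with $\Phi(g_ex,g_ey)=e\Phi(x,y)$.

Since $k=2k-2$, the period map of $\cB^\circ$ is dominant. Moreover, $\mathrm O(\Phi)(F)$ exchanges the two components of $\Omega$. So, outside a nowhere dense analytic subset of $\Omega$, every period defines a Hodge structure which is Hodge isometric to some $\Lambda_{b'}$ with $b'\in\cB^\circ$. For $X$ very general with period $z$, this applies to the countably many points $g_ez$. We obtain K3 surfaces $X_e$ and Hodge isomorphisms $\psi_e\colon T(X)\to T(X_e)$ with
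\[
(\psi_ex,\psi_ey)=(ex,y).
\]
They are algebraic by Lemma \ref{lem:two}. Taking $e=\lambda$ proves the first statement.

\smallskip
Let $\psi\colon T(X)\to T(X')$ be a non-zero Hodge morphism. It is an isomorphism, and $(\psi x,\psi y)=(ex,y)$ for some $e\in E_X=F$. By the Hodge--Riemann relations, $e$ is totally positive. Then, $\psi\circ\psi_e^{-1}$ is a Hodge isometry, so it is algebraic by \cite{Bus,Huy}. Hence, $\psi$ is algebraic. By the K\"unneth formula, the Hodge classes on $X\times X'$ are spanned by such morphisms and by products of divisor classes.
\end{proof}
\end{thm}

\begin{rmk}
The surfaces $X_e$ and $X_{e'}$ are Hodge isometric only if $e/e'$ is a square in $F$. As $F$ has odd degree, the $X_\lambda$ with $\lambda$ a square-free positive integer are pairwise not Hodge isometric.
\end{rmk}

\begin{thebibliography}{99}
\bibitem{BGS} E.~Bayer-Fluckiger, B.~van Geemen, and M.~Sch\"utt. K3 surfaces with real or complex multiplication. Preprint, 2024.
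\bibitem{Ber} L.~Berger. Towers of surfaces dominated by products of curves and elliptic curves of large rank over function fields. \emph{J. Number Theory}, 128, 2008.
\bibitem{Bor} A.~Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. \emph{J. Differential Geom.}, 6, 1972.
\bibitem{Bus} N.~Buskin. Every rational Hodge isometry between two K3 surfaces is algebraic. \emph{J. Reine Angew. Math.}, 755, 2019.
\bibitem{Cas} J.~W.~S. Cassels. An embedding theorem for fields. \emph{Bull. Austral. Math. Soc.}, 14, 1976.
\bibitem{HodgeII} P.~Deligne. Th\'eorie de Hodge II. \emph{Publ. Math. IH\'ES}, 40, 1971.
\bibitem{WeilII} P.~Deligne. La conjecture de Weil II. \emph{Publ. Math. IH\'ES}, 52, 1980.
\bibitem{EG} H.~Esnault and M.~Groechenig. Cohomologically rigid local systems and integrality. \emph{Selecta Math.}, 24, 2018.
\bibitem{Flo} S.~Floccari. K3 surfaces associated with varieties of generalized Kummer type. Preprint, 2025.
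\bibitem{FF} S.~Floccari and L.~Fu. The hyper-Kummer construction. arXiv:2607.07528, 2026.
\bibitem{GL} O.~Gabber and F.~Loeser. Faisceaux pervers $\ell$-adiques sur un tore. \emph{Duke Math. J.}, 83, 1996.
\bibitem{vG} B.~van Geemen. Real multiplication on K3 surfaces and Kuga--Satake varieties. \emph{Michigan Math. J.}, 56, 2008.
\bibitem{vGS} B.~van Geemen and M.~Sch\"utt. On families of K3 surfaces with real multiplication. \emph{Forum Math. Sigma}, 13, 2025.
\bibitem{Huy} D.~Huybrechts. Motives of isogenous K3 surfaces. \emph{Comment. Math. Helv.}, 94, 2019.
\bibitem{Ill} L.~Illusie. Complexe de de Rham--Witt et cohomologie cristalline. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 12, 1979.
\bibitem{Jan} U.~Jannsen. Motives, numerical equivalence, and semi-simplicity. \emph{Invent. Math.}, 107, 1992.
\bibitem{Ka90} N.~Katz. \emph{Exponential sums and differential equations}. Ann. of Math. Stud. 124, 1990.
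\bibitem{Ka12} N.~Katz. \emph{Convolution and equidistribution}. Ann. of Math. Stud. 180, 2012.
\bibitem{KM} N.~Katz and W.~Messing. Some consequences of the Riemann hypothesis for varieties over finite fields. \emph{Invent. Math.}, 23, 1974.
\bibitem{Laf} L.~Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. \emph{Invent. Math.}, 147, 2002.
\bibitem{LS} Y.~Lekili and N.~Sheridan. Rigidity, flexibility, and a sign error. arXiv:2610.30976, 2026.
\bibitem{Lie} D.~Lieberman. Numerical and homological equivalence of algebraic cycles on Hodge manifolds. \emph{Amer. J. Math.}, 90, 1968.
\bibitem{LoS} F.~Loeser and C.~Sabbah. \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes. \emph{Comment. Math. Helv.}, 66, 1991.
\bibitem{OAI1} OpenAI. Algebraic Kuga--Satake correspondences and Hodge conjectures on a K3 quadratic locus. Preprint, github.com/openai/math, 2026.
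\bibitem{OAI2} OpenAI. Algebraicity of Kuga--Satake correspondences for K3 surfaces; The rational Hodge conjecture for products of K3 surfaces. Preprints, withdrawn on 7 October 2026.
\bibitem{Par} K.~Paranjape. Abelian varieties associated to certain K3 surfaces. \emph{Compositio Math.}, 68, 1988.
\bibitem{RM} J.~Ram\'on Mar\'i. On the Hodge conjecture for products of certain surfaces. \emph{Collect. Math.}, 59, 2008.
\bibitem{Sch} U.~Schlickewei. The Hodge conjecture for self-products of certain K3 surfaces. \emph{J. Algebra}, 324, 2010.
\bibitem{Tsi} J.~Tsimerman. The Andr\'e--Oort conjecture for $\mathcal A_g$. \emph{Ann. of Math.}, 187, 2018.
\bibitem{Var2} M.~Varesco. The Hodge conjecture for powers of K3 surfaces of Picard number 16. Preprint, 2022.
\bibitem{Var} M.~Varesco. Hodge similarities, algebraic classes, and Kuga--Satake varieties. Preprint, 2023.
\bibitem{Zar} Yu.~Zarhin. Hodge groups of K3 surfaces. \emph{J. Reine Angew. Math.}, 341, 1983.
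\end{thebibliography}

\end{document}
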